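\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{code}[theorem]{Code}

\newcommand{\F}{\mathbb{F}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\nm}{\mathrm{nm}}

\title{Asymptotically Optimal Graph Codes of Ramsey Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A binary graph code on $n$ vertices has distance at least $n-k+1$ if no two of its graphs agree on a set of $k$ vertices. Its dimension is then at most $\binom k2$, and random linear codes approach this bound whenever $k=\omega(\log n)$.

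Kopparty, Potukuchi, and Sha asked for explicit codes with the optimal trade-off, and identified $k=o(n)$ as particularly difficult because of its connection with Ramsey graphs. Their explicit codes for this regime need $k=\Omega(\sqrt n)$ and have dimension of order $k\log n/\sqrt n$. We give
\begin{enumerate}
\item Strongly explicit linear codes of dimension $(1-o(1))\binom k2$ for every $k$ between $2^{(\log\log n)^{C}}$ and $n$, where $C$ is an absolute constant.
\item Linear codes of dimension $(1-o(1))\binom k2$ for every $k=\omega(\log n)$, constructed in deterministic quasi-polynomial time.
\end{enumerate}
In both cases, every nonzero codeword has neither a clique nor an independent set of size $k$.
\end{abstract}

\section{Introduction}

This paper gives explicit constructions of \emph{error-correcting graph codes}. Such a code is a family of graphs on the vertex set $[n]$ whose members can still be told apart after many vertices have been deleted.

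\medskip
\noindent{\bf Definition: (Graph Distance)\quad} The distance between graphs $G$ and $G'$ on $[n]$ is the least number of vertices whose deletion leaves the two graphs equal.
\medskip

Our codes are linear over $\F_2$, with symmetric difference as addition. A linear code has distance at least $n-k+1$ exactly when no nonzero codeword has an independent set of size $k$. We use $k$, the number of surviving vertices, as the main parameter.

For small $k$, this is a Ramsey problem. Two linearly independent codewords color the edges of $K_n$ with the four elements of $\F_2^2$. A monochromatic $k$-set would be an independent set in some nonzero combination of the two. Thus a code of dimension just $2$ forces $k=\Omega(\log n)$, and constructing one means constructing a Ramsey coloring. We show that far into this regime one can explicitly obtain nearly the largest possible dimension.

\subsection{Dimension versus distance and prior work}

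Codes in this metric were introduced by Yohananov and Yaakobi~\cite{YY19}. Restriction to any $k$ vertices is injective on a code of distance at least $n-k+1$, which gives the Singleton bound
\begin{equation}\label{eq:sing}
\dim \mathcal C\le \binom k2 .
\end{equation}
For constant relative distance $\delta\approx 1-k/n$, this says that the rate $R=\dim\mathcal C/\binom n2$ is at most $(1-\delta)^2+o(1)$. Explicit codes meet the bound over large fields~\cite{YY19}. For binary codes correcting a few erased vertices, see~\cite{YY19,YEY20,Zab26}.

Kopparty, Potukuchi, and Sha~\cite{KPS25} showed that random binary linear codes approach~\eqref{eq:sing}. They constructed explicit codes of positive rate for every constant $\delta<1$, and analogues of dual-BCH codes for $\delta=1-o(1)$. Chen, Cheraghchi, and Shagrithaya~\cite{CCS25} improved the rate for constant $\delta$, and obtained the optimal rate in the bipartite version of the problem with constant erasure fractions. Table~\ref{tab} compares these constructions with ours.

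\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
Code & Range & Size & Construction\\ \hline
Random linear \cite{KPS25} & all $k$ & $\dim=\binom k2-O(k\log n)$ & randomized\\
\cite{YY19} & $\delta\le 1/2$ & $R=1-2\delta-o(1)$ & explicit\\
Concatenated \cite{KPS25} & constant $\delta$ & $R=(1-\delta^{1/3})^6-o(1)$ & explicit\\
Concatenated \cite{KPS25} & constant $\delta$ & $R=(1-\delta^{1/4})^8-o(1)$ & strongly explicit\\
\cite{CCS25} & constant $\delta$ & $R=(1-\delta^{1/2})^4-o(1)$ & strongly explicit\\
Dual-BCH \cite{KPS25} & $k=\Omega(\sqrt n)$ & $\dim=\Omega(k\log n/\sqrt n)$ & strongly explicit\\ \hline
Theorem~\ref{thm:main} & $k\ge 2^{(\log\log n)^C}$ & $\dim=(1-o(1))\binom k2$ & strongly explicit\\
Theorem~\ref{thm:quasi} & $k=\omega(\log n)$ & $\dim=(1-o(1))\binom k2$ & time $2^{\polylog\, n}$
\end{tabular}
\caption{Binary graph codes of distance at least $n-k+1$.}\label{tab}
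\end{table}

\subsection{Results}

We prove the following.
\begin{enumerate}
\item There are absolute constants $C,c>0$ such that for all large $n$ and all $2^{(\log\log n)^C}\le k\le n$, there is a strongly explicit linear graph code of distance at least $n-k+1$ and dimension at least
\[
\bigl(1-(\log k)^{-c}\bigr)\binom k2
\]
(Theorem~\ref{thm:main}). For constant $\delta$ this is the optimal rate $(1-\delta)^2-o(1)$. For $k=n^{0.51}$ it raises the dimension from the $\Theta(n^{0.01}\log n)$ of the dual-BCH codes to $(\frac12-o(1))n^{1.02}$. It remains asymptotically optimal for $k$ far below $\sqrt n$.
\item For every $k=\omega(\log n)$, a linear graph code of distance at least $n-k+1$ and dimension $(1-o(1))\binom k2$ can be constructed deterministically in time $2^{\polylog\, n}$ (Theorem~\ref{thm:quasi}). This is the entire range in which the probabilistic argument gives asymptotically optimal codes.
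\end{enumerate}
The nonzero codewords also have no cliques of size $k$, so these are ``graph codes of Ramsey graphs'' in the sense of~\cite{KPS25}.

\subsection{Techniques}

We assign the edge $\{x,y\}$ with $x<y$ to \emph{row} $x$. The construction has four steps.
\begin{enumerate}
\item We begin with the approach of~\cite{CCS25}. Each row is hashed into small cells by a seeded extractor, each cell carries an inner code, and an outer code repairs the cells that fail. The seed has to vary from row to row. When $k$ is small, however, all the surviving rows may have the same seed.
\item We therefore let each \emph{edge} choose a seed, which we call its class, as a pseudorandom function of both endpoints. Using deterministically extracted bits as a seed is an idea of Gabizon, Raz, and Shaltiel~\cite{GRS06}. Each edge also chooses a short vector, which serves as its column in the generator matrix of the inner code.
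\item To lose almost no dimension, the vectors in a cell must span as soon as their number slightly exceeds their length. This concerns the joint distribution of many labels in one row, and the definition of a two-source extractor does not control it. We obtain it from a matrix in which any large set of rows fools DNFs outside a small set of columns (Lemma~\ref{lem:dnf}). The matrix is a variant of the Chattopadhyay--Zuckerman extractor~\cite{CZ19}, and we handle many output bits at once by an $\mathrm{AC}^0$ argument like that of Li~\cite{Li15}. Two-source non-malleable extractors~\cite{LZ24} have a related property.
\item The first surviving row keeps $k-1$ edges and the last keeps none. To use all of them, we split the message into layers, as in multilevel concatenation~\cite{BZ74}. Higher layers can be read only in earlier rows, and are given outer codes of correspondingly smaller dimension. These dimensions add up to nearly $\binom k2$.
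\end{enumerate}

\subsection{Concluding thoughts and questions}

One would like a polynomial-time construction for every $k=\omega(\log n)$. We do not achieve this: below $2^{(\log\log n)^C}$, our construction takes quasi-polynomial time. The full statement would give explicit Ramsey colorings beyond the best known ones, which have $k=\polylog\,n$~\cite{Li23}.

The case $k=\polylog\,n$ is the natural next target. Theorem~\ref{thm:layered} reduces it to computing a spanning labeling with polylogarithmic threshold. The classes of such a labeling would form a two-source disperser for $\ell$-bit sources of entropy $O(\log \ell)$, with $\Omega(\log\ell)$ output bits. We know of no explicit disperser with these parameters.

Our strongly explicit codes can be decoded from any $k$ surviving vertices in time $\poly(k,\log n)$ by Gaussian elimination. We leave open efficient decoding when the corrupted vertices are unknown.

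\paragraph{Organization of this paper:} Section~\ref{sec:basics} fixes notation. Section~\ref{sec:layered} turns suitable edge labelings into graph codes. Section~\ref{sec:quasi} finds such labelings in quasi-polynomial time, and Section~\ref{sec:explicit} constructs them strongly explicitly.

\section{Graph codes and extractors: Basics}\label{sec:basics}

\paragraph{Definitions and notations.}
Logarithms are to base $2$. Throughout, $n$ is sufficiently large and $L=\log n$. Two distributions are \emph{$\xi$-close} if their statistical distance is at most $\xi$. A random variable has \emph{min-entropy} at least $\kappa$ if it takes no value with probability more than $2^{-\kappa}$. We use freely that $\F_{2^m}$ can be constructed deterministically in time $\poly(m)$~\cite{Sho90}.

\begin{definition}[Ramsey code]
A linear space of graphs on $[n]$ is a \emph{$k$-Ramsey code} if none of its nonzero members has a clique or an independent set of size $k$. It is \emph{strongly explicit} if it has a basis for which any given entry of any given basis graph can be computed in time $\polylog\,n$.
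\end{definition}

A $k$-Ramsey code has distance at least $n-k+1$.

A function $\Ext:\zo^\ell\times\zo^d\to\zo^m$ is a \emph{strong $(\kappa,\xi)$-extractor} if $(W,\Ext(X,W))$ is $\xi$-close to uniform whenever $X$ has min-entropy at least $\kappa$ and $W$ is uniform and independent of $X$.

\begin{theorem}[\cite{GUV09}]\label{thm:guv}
There is a constant $c_0\ge1$ with the following property. For $0<\xi<1/2$, $c_0\log(\ell/\xi)\le\kappa\le\ell$, $d\ge c_0\log(\ell/\xi)$, and $m\le\kappa/2$, there is a strong $(\kappa,\xi)$-extractor $\zo^\ell\times\zo^d\to\zo^m$ computable in time $\poly(\ell,d)$.
\end{theorem}

\section{Optimal graph codes from edge labelings: Layered Codes}\label{sec:layered}

The following parameters depend only on $n$:
\[
\lambda=\bigl\lceil c_0\log(\lceil L\rceil L^7)\bigr\rceil,\qquad D=2^{5\lambda},\qquad \rho=L^{-3}.
\]
Thus $L^{40}\le D\le L^{O(1)}$. The letter $t$ always denotes an integer with $1000\le t\le L^4$, and $w=\lceil t^{2/3}\rceil$.

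\subsection{Spanning labelings}

\begin{definition}[Spanning labeling]
A \emph{$t$-labeling} gives each $(x,y)\in[n]^2$ a class $\cl(x,y)\in[D]$ and a vector $r(x,y)\in\F_2^t$. Write $r_{\le j}$ for the first $j$ coordinates of $r$.
\begin{itemize}
\item A \emph{task} is a triple $(Y,a,j)$ with $a\in[D]$, $j\in[t]$, $Y\subseteq[n]$, and $|Y|=(j+w)D$. Row $x$ \emph{solves} it if no affine hyperplane of $\F_2^j$ contains
\[
\{r_{\le j}(x,y): y\in Y,\ \cl(x,y)=a\}.
\]
\item The labeling is \emph{$K$-spanning} if for every $A\subseteq[n]$ with $|A|\ge K$, there is $Z\subseteq[n]$ with $|Z|\le K$ such that every task with $Y\cap Z=\emptyset$ is solved by all but a $\rho$ fraction of the rows in $A$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:random}
A row with independent uniform labels fails a given task with probability at most $3\exp(-t^{1/3}/16)$.
\end{lemma}

\begin{proof}
The number $N$ of $y\in Y$ with class $a$ is binomial with mean $j+w\le 2t$. By the Chernoff bound, $\Pr[N<j+w/2]\le\exp(-w^2/16t)$. There are fewer than $2^{j+1}$ affine hyperplanes, so given $N\ge j+w/2$, the $N$ vectors lie in one of them with probability at most $2^{1-w/2}$. Since $w\le t$, this is at most $2\exp(-w^2/16t)$. Finally, $w^2/t\ge t^{1/3}$.
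\end{proof}

\subsection{Layered graph codes}

We need a hash function that uses almost all the entropy of its input, together with a way of choosing its seed. The following lemma is proved at the end of the section.

\begin{lemma}\label{lem:hash}
Let $H$ be an integer and $U=DH$, with $2^{64\lambda}\le U\le n$. There are a set $\Sigma$ with $|\Sigma|\le U^{1/8}$ and maps $\pi:[n]\times[D]\to\Sigma$ and $g:[n]\times\Sigma\to[H]$, computable in time $\polylog\,n$, with the following properties. If $X$ is uniform on any set of at least $U$ vertices, and $a\in[D]$ and $\sigma\in\Sigma$ are uniform and independent of $X$, then
\begin{enumerate}
\item $\pi(X,a)$ is $L^{-6}$-close to uniform on $\Sigma$;
\item $(\sigma,g(X,\sigma))$ is $L^{-6}$-close to uniform on $\Sigma\times[H]$.
\end{enumerate}
\end{lemma}

Let $L^{C_0}\le k\le n$, where $C_0$ is a sufficiently large constant, and put
\[
H=\lfloor k/(tD)\rfloor,\qquad U=DH,\qquad J=t-3w.
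\]
Since $t$, $D$, and $2^\lambda$ are all $L^{O(1)}$, we may choose $C_0$ so that Lemma~\ref{lem:hash} applies and
\begin{equation}\label{eq:params}
(1-1/t)k\le tU\le k,\qquad U\ge k^{0.9},\qquad H\ge k^{0.8},\qquad k^{-1/4}\le\rho .
\end{equation}
Let $m$ be the least power of two with $m\ge 2L$. Then $m$ divides $D$, and
\begin{equation}\label{eq:group}
4\rho m\le 16L^{-2}\le t^{-1/3}\le w/t .
\end{equation}

\begin{code}[Layered Code]\label{code}
Fix a $t$-labeling. Call the $U$ elements of $[D]\times[H]$ \emph{cells}. The cell of the edge $\{x,y\}$ with $x<y$ is
\[
c(x,y)=\bigl(a,\ g(y,\pi(x,a))\bigr),\qquad\text{where } a=\cl(x,y).
\]
Split the cells into $U/m$ consecutive groups of size $m$, and identify $\F_{2^m}$ linearly with $\F_2^m$. Since $nU\le 2^m$, we can use binary expansions to give each pair of a row $x$ and a group $\gamma$ its own element $\theta_{x,\gamma}\in\F_{2^m}$. For a polynomial $f$ over $\F_{2^m}$, let $f[x,c]$ be the $i$th bit of $f(\theta_{x,\gamma})$, where $c$ is the $i$th cell of group $\gamma$.

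A message is a tuple $(f_1,\dots,f_{J-1})$ of polynomials over $\F_{2^m}$ with $\deg f_j<(J-j)U^2/m$. It is encoded as the graph
\[
G(x,y)=\sum_{j=1}^{J-1} r_j(x,y)\cdot f_j[x,c(x,y)]\in\F_2\qquad(x<y).
\]
\end{code}

\begin{theorem}\label{thm:layered}
Let $L^{C_0}\le k\le n$. If the labeling is $K$-spanning with $K\le\sqrt k$, then Code~\ref{code} is a $k$-Ramsey code of dimension at least $(1-7t^{-1/3})\binom k2$. An entry of a basis graph can be computed from one label in time $\polylog\,n$.
\end{theorem}

\begin{proof}
The encoding is $\F_2$-linear. Suppose that a nonzero message has a graph $G$ that is constant on the edges inside a $k$-set $S$. We derive a contradiction, which also shows that the encoding is injective.

Let $j$ be the largest index with $f_j\ne0$. Let $A$ be the first $(t-j-2w)U$ vertices of $S$, and $T$ the last $(j+2w)U$. Both sets have size at least $U$. Since $tU\le k$, every vertex of $A$ precedes every vertex of $T$. Define
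\[
A_{a,\sigma}=\{x\in A:\pi(x,a)=\sigma\},\qquad T_{\sigma,b}=\{y\in T: g(y,\sigma)=b\}.
\]
Call $(x,a,b)\in A\times[D]\times[H]$ \emph{good} if row $x$ solves some task $(Y,a,j)$ with $Y\subseteq T_{\pi(x,a),b}$.

\medskip
\noindent\textbf{Most triples are good.} Choose $(x,a,b)$ uniformly and put $\sigma=\pi(x,a)$. Whenever $|A_{a,\sigma}|\ge K$, let $Z_{a,\sigma}$ be the exceptional set that the spanning property provides for $A_{a,\sigma}$. The triple is good unless one of four events occurs.
\begin{enumerate}
\item $|A_{a,\sigma}|<K$. For each $a$, this holds for at most $K|\Sigma|$ rows. Its probability is at most $KU^{-7/8}\le\rho$, by~\eqref{eq:params}.

\item $|T_{\sigma,b}|<(j+w)D$. Call such a pair $(\sigma,b)$ \emph{light}. The average of $|T_{\sigma,b}|$ is $(j+2w)D$, and $j+2w\le t$. So when $X$ is uniform on $T$, the distribution in part~2 of Lemma~\ref{lem:hash} gives each light pair at most $1-w/t$ times its uniform probability. Hence the fraction of light pairs is at most $L^{-6}t/w\le L^{-4}$. By part~1, the event has probability at most $L^{-4}+L^{-6}\le\rho$.

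\item Event 1 does not occur, and $T_{\sigma,b}$ meets $Z_{a,\sigma}$. Given $x$ and $a$, the sets $T_{\sigma,b}$ are disjoint, so this holds for at most $K$ values of $b$. Its probability is at most $K/H\le\rho$.

\item None of the above occurs, and row $x$ fails the task $(Y,a,j)$, where $Y$ consists of the first $(j+w)D$ elements of $T_{\sigma,b}$. The task and the first three events are determined by $(a,\sigma,b)$. Given these values, $x$ is uniform on $A_{a,\sigma}$. By the spanning property, the probability is at most $\rho$.
\end{enumerate}
Thus at most $4\rho|A|U$ triples are not good.

\medskip
\noindent\textbf{Distance.} Let $(x,a,b)$ be good, witnessed by $Y$. Put $c=(a,b)$ and $u=(f_1[x,c],\dots,f_j[x,c])$. Every $y\in Y$ with $\cl(x,y)=a$ satisfies $x<y$ and $c(x,y)=c$, so
\[
G(x,y)=\langle r_{\le j}(x,y),u\rangle .
\]
The left side does not depend on $y$, and the vectors $r_{\le j}(x,y)$ lie in no affine hyperplane. Hence $u=0$, and in particular $f_j[x,c]=0$.

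It follows that $f_j(\theta_{x,\gamma})=0$ whenever $x\in A$ and all $m$ cells of $\gamma$ form good triples with $x$. By~\eqref{eq:group}, the number of roots of $f_j$ is at least
\[
(1-4\rho m)\frac{|A|U}{m}\ \ge\ \Bigl(1-\frac wt\Bigr)(t-j-2w)\frac{U^2}{m}\ \ge\ (J-j)\frac{U^2}{m}.
\]
This exceeds $\deg f_j$, a contradiction.

\medskip
\noindent\textbf{Dimension.} By~\eqref{eq:params} and $t\ge1000$, the dimension over $\F_2$ is
\[
\binom J2U^2\ \ge\ \frac{k^2}{2}\Bigl(1-\frac{3w+1}{t}\Bigr)^2\Bigl(1-\frac1t\Bigr)^2\ \ge\ \frac{k^2}{2}\Bigl(1-\frac{6w+4}{t}\Bigr)\ \ge\ (1-7t^{-1/3})\binom k2 .
\]

\medskip
\noindent\textbf{Explicitness.} Take as a basis the messages with a single nonzero term, whose coefficient is a basis element of $\F_{2^m}$ over $\F_2$. An entry of such a codeword requires one label, one evaluation each of $\pi$ and $g$, and one exponentiation in $\F_{2^m}$.
\end{proof}

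\subsubsection*{Proof of Lemma~\ref{lem:hash}}

\begin{proof}
View vertices as $\lceil L\rceil$-bit strings. Put $\xi=L^{-7}$ and $\kappa=\lfloor\log U\rfloor\ge64\lambda$, and note that $2^{-\lambda}\le\xi$. We build $g$ by repeated extraction, as in~\cite{WZ99}.

Suppose we have a strong extractor for min-entropy $\kappa$ with $\kappa-\Delta$ output bits, where $\Delta>3\lambda$. Initially the output is empty and $\Delta=\kappa$. Fix the seed. Except with probability $2^{-\lambda}$ over the output, the source conditioned on that output has min-entropy at least $\Delta-\lambda$. So Theorem~\ref{thm:guv}, with a fresh $\lambda$-bit seed, extracts $\lfloor(\Delta-\lambda)/2\rfloor$ further bits, and the error grows by at most $2\xi$.

Each step at least halves $\Delta-\lambda-1$. After at most $\lceil\log(\kappa/\lambda)\rceil$ steps we have $\Delta\le3\lambda$. Let $\Sigma$ be the set of combined seeds. Since $\kappa\ge64\lambda$, their length is at most $\lambda\lceil\log(\kappa/\lambda)\rceil\le\kappa/8$.

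The output now ranges over at least $2^{\kappa-3\lambda}\ge2^\lambda H$ values. Define $g$ by reducing it modulo $H$, which adds error at most $2^{-\lambda}$. The total error is $O(\xi\log L)\le L^{-6}$.

For $\pi$, use Theorem~\ref{thm:guv} with min-entropy $\kappa$, error $\xi$, seed length $\log D$, and output length $\log|\Sigma|$.
\end{proof}

\section{Graph codes for the whole range: quasi-polynomial time}\label{sec:quasi}

A spanning labeling is certified by conditions on polylogarithmically many vertices at a time, however large $k$ is. This allows us to search for one.

\begin{theorem}\label{thm:quasi}
For all $2\le k\le n$, one can construct deterministically, in time $2^{\polylog\,n}$, a basis of a $k$-Ramsey code of dimension at least
\[
\left(1-O\Bigl(\frac{\log n}{k}+\frac1{\log n}\Bigr)\right)\binom k2 .
\]
\end{theorem}

\begin{proof}
Let $t=\lfloor L^4\rfloor$, $K_0=2tD+2$, and $K=K_0/\rho=L^{O(1)}$.

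First suppose $k\ge\max\{L^{C_0},K^2\}$. A \emph{violation} is a task together with $K_0$ rows that all fail it. In a random labeling, rows fail a given task independently, each with probability at most $n^{-2}$ by Lemma~\ref{lem:random}. There are at most $n^{2tD+1}$ tasks, so the expected number of violations is at most
\[
n^{2tD+1}\cdot n^{K_0}\cdot n^{-2K_0}<1.
\]
There are $2^{\polylog\,n}$ possible violations, each depending on $\polylog\,n$ label bits. The method of conditional expectations therefore finds a labeling with no violation in time $2^{\polylog\,n}$. This labeling is $K$-spanning, with $Z=\emptyset$, and Theorem~\ref{thm:layered} gives the code.

Otherwise $k\le L^{O(1)}$, and we derandomize the existence argument of~\cite{KPS25} directly. Let $\Delta=\binom k2-\lceil kL\rceil-1$. We may assume $\Delta>0$, since otherwise the zero code suffices. Give each edge $e$ a uniform vector $v_e\in\F_2^\Delta$. The vectors inside a fixed $k$-set lie in an affine hyperplane with probability less than $2^{\Delta+1-\binom k2}\le n^{-k}$. There are at most $n^k=2^{\polylog\,n}$ such sets, each involving $\polylog\,n$ bits. Conditional expectations again finds an assignment for which this never happens. The graphs $e\mapsto\langle u,v_e\rangle$, for $u\in\F_2^\Delta$, form a $k$-Ramsey code of dimension $\Delta$.
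\end{proof}

\section{Strongly explicit graph codes with very high distance}\label{sec:explicit}

We now prove the main result.

\begin{theorem}\label{thm:main}
There are constants $C,c>0$ such that for all large $n$ and all $k$ with $2^{(\log\log n)^C}\le k\le n$, there is a strongly explicit $k$-Ramsey code on $n$ vertices of dimension at least $\bigl(1-(\log k)^{-c}\bigr)\binom k2$.
\end{theorem}

The labels will be entries of the following matrix.

\begin{lemma}\label{lem:dnf}
There is a constant $C_1\ge1$ such that the following holds. Let $v$ be sufficiently large, let $\ell\le v\le s$, and suppose $K=2^{(\log s)^{C_1}}\le2^\ell$. There is a function $E:\zo^\ell\times\zo^\ell\to\zo$, computable in time $\poly(v,\log s)$, with this property.

For every $A\subseteq\zo^\ell$ with $|A|\ge K$, there is $Z\subseteq\zo^\ell$ with $|Z|\le K$ such that for all distinct $z_1,\dots,z_h\notin Z$ with $h\le v$, and every DNF $\varphi$ on $h$ variables with at most $s$ terms,
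\[
\Pr_{x\in A}\bigl[\varphi(E(x,z_1),\dots,E(x,z_h))=1\bigr]\ \ge\ \Pr_{u\in\zo^h}[\varphi(u)=1]-\frac1v .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:dnf}]
Let $C=13C_1$ and $t=\lfloor(\frac12\log k)^{1/(3C_1)}\rfloor$. For large $n$ we have $(\log L)^4\le t\le L^4$ and $k\ge L^{C_0}$. Apply Lemma~\ref{lem:dnf} with
\[
\ell=2\lceil L\rceil,\qquad v=2tD(t+\log D),\qquad s=2^{4t^2}.
\]
Here $\max\{\ell,2/\rho\}\le v\le L^{O(1)}\le 2^t$, and $K\le2^{t^{3C_1}}\le\sqrt k$.

Encode the vertices, and also the pairs $(y,i)$ with $y\in[n]$ and $i\le t+\log D$, injectively as $\ell$-bit strings. A label consists of $t+\log D$ bits. Let the $i$th bit of the label of $(x,y)$ be $E(x,(y,i))$. Labels are computable in time $\polylog\,n$.

We check that this labeling is $K$-spanning. Given $A$ with $|A|\ge K$, take the set of columns from Lemma~\ref{lem:dnf}, and let $Z$ consist of the at most $K$ vertices $y$ for which some $(y,i)$ is in that set. Consider a task $(Y,a,j)$ with $Y\cap Z=\emptyset$. It involves at most $v$ label bits of a row. The row solves it exactly when some $j+1$ elements of $Y$ have class $a$ and have affinely independent vectors $r_{\le j}$. Listing these elements and their vectors expresses this as a DNF with at most
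\[
(v2^t)^{t+1}\le2^{2t(t+1)}\le s
\]
terms. By Lemmas~\ref{lem:random} and~\ref{lem:dnf}, the fraction of rows in $A$ that fail is at most $3\exp(-t^{1/3}/16)+1/v\le\rho$.

Theorem~\ref{thm:layered} now applies, and $7t^{-1/3}\le(\log k)^{-c}$ for $c=1/(10C_1)$ and large $n$.
\end{proof}

\subsubsection*{Proof of Lemma~\ref{lem:dnf}}

We use the ingredients of the Chattopadhyay--Zuckerman extractor. The first is a non-malleable extractor.

\begin{theorem}[\cite{CGL20}]\label{thm:nm}
Given $\ell,\tau\ge1$ and $0<\epsilon<1/2$, there is $\kappa=O(\tau\log^2(\ell/\epsilon))$ such that, if $\kappa\le\ell$, there is a polynomial-time function $\nm:\zo^\ell\times\zo^d\to\zo$ with $d=O(\tau^2\log^2(\ell/\epsilon))$ and the following property. Let $X$ have min-entropy at least $\kappa$, let $W\in\zo^d$ be uniform and independent of $X$, and let $\psi_1,\dots,\psi_\tau:\zo^d\to\zo^d$ have no fixed points. Then replacing the first coordinate of
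\[
\bigl(\nm(X,W),\ \nm(X,\psi_1(W)),\dots,\nm(X,\psi_\tau(W)),\ W\bigr)
\]
by an independent uniform bit changes the distribution by at most $\epsilon$ in statistical distance.
\end{theorem}

If $\kappa\le\ell-1$, then necessarily $d\ge\log(1/\epsilon)-1$. Indeed, for any one seed, $\nm$ is constant on some set of $2^{\ell-1}$ inputs, and the uniform source on that set has error at least $2^{-d-1}$.

The second ingredient is a resilient function. The \emph{influence} of a set $Q$ of variables is the probability that a uniform assignment to the other variables leaves the function undetermined.

\begin{theorem}[\cite{CZ19}]\label{thm:res}
For every $\alpha>0$ there is $\beta>0$ such that for all large $P$ there is a monotone $F:\zo^P\to\zo$ with the following properties. It is computable in time $\poly(P)$ and by a depth-$4$ circuit of size $\poly(P)$. Its mean is within $P^{-\beta}$ of $1/2$. Every set of at most $P^{1-\alpha}$ variables has influence at most $P^{-\beta}$.
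\end{theorem}

Finally, we need two facts about bounded independence.

\begin{theorem}\label{thm:indep}\leavevmode
\begin{enumerate}
\item {\rm(\cite{Bra10})} For circuits of a fixed depth and size at most $M$, with unbounded fan-in AND and OR gates and negations, there is $\tau=(\log(M/\eta))^{O(1)}$ such that the acceptance probabilities under a $\tau$-wise independent distribution and under the uniform distribution differ by at most $\eta$.
\item {\rm(\cite{AGM03})} If every set of at most $\tau$ coordinates of a distribution on $\zo^N$ is $\eta$-close to uniform, then the distribution is $2N^\tau\eta$-close to a $\tau$-wise independent one.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:dnf}]
\textbf{Parameters.} Let $\alpha=1/(4c_0)$, and take $\beta$ from Theorem~\ref{thm:res}. Let $P$ be the least power of two with $P\ge v^{\max\{4c_0,\,3/\beta\}}$, and let $F$ be the resilient function on $P$ variables. Put $\xi=P^{-2\alpha}$, so that $c_0\log(\ell/\xi)\le\log P$.

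The circuits below have depth at most $7$, not counting negations, and size $s\cdot\poly(P)=s^{O(1)}$. Choose $\tau=(\log s)^{O(1)}$ so that part~1 of Theorem~\ref{thm:indep} applies to them with error $1/(3v)$. Put $\epsilon=(vP)^{-10\tau}$.

For these values, the parameters $\kappa$ and $d$ of Theorem~\ref{thm:nm} are $(\log s)^{O(1)}$. Choose $C_1$ so that $\max\{\kappa+1,2d\}\le\log K$. Since $\log K\le\ell$, the function $\nm$ exists, and $d\ge\log(1/\epsilon)-1>2\log P$. Theorem~\ref{thm:guv} gives a strong $(2d,\xi)$-extractor
\[
\Ext:\zo^\ell\times\F_P\to\zo^{d-2\log P},
\]
where we identify $\F_P$ with $\zo^{\log P}$.

\medskip
\noindent\textbf{The matrix.} For $z\in\zo^\ell$, let $q_z$ be the polynomial over $\F_P$ of degree less than $\ell$ whose coefficients are the bits of $z$. Define
\[
W(z,p)=\bigl(p,\ q_z(p),\ \Ext(z,p)\bigr)\in\zo^d,\qquad
E(x,z)=F\Bigl(\bigl(\nm(x,W(z,p))\bigr)_{p\in\F_P}\Bigr).
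\]
This takes time $\poly(v,\log s)$.

\medskip
\noindent\textbf{The exceptional columns.} Let $X$ be uniform on $A$. Call a seed $u\in\zo^d$ \emph{bad} if there are $u_1,\dots,u_\tau\ne u$ such that replacing the first coordinate of
\[
\bigl(\nm(X,u),\ \nm(X,u_1),\dots,\nm(X,u_\tau)\bigr)
\]
by an independent uniform bit changes the distribution by more than $\sqrt\epsilon$. Apply Theorem~\ref{thm:nm} with maps $\psi_i$ that send each bad seed to its witnesses $u_i$. This shows that at most a $\sqrt\epsilon$ fraction of the seeds are bad. Replacing coordinates one at a time shows that any $\tau$ or fewer distinct seeds that are not bad give jointly $\tau\sqrt\epsilon$-close to uniform bits.

Let $B\subseteq\zo^{d-2\log P}$ be the set of suffixes of bad seeds. Its density is at most $P^2\sqrt\epsilon\le\xi$. Define
\[
Z=\Bigl\{z:\ \Pr_{p\in\F_P}[\Ext(z,p)\in B]>2\xi\Bigr\}.
\]
Then $|Z|<2^{2d}\le K$, since otherwise the uniform distribution on $Z$ would contradict the extractor property.

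\medskip
\noindent\textbf{Independence.} Fix distinct $z_1,\dots,z_h\notin Z$ with $h\le v$. Let $Q_i$ be the set of $p\in\F_P$ for which $\Ext(z_i,p)\in B$, or $q_{z_i}(p)=q_{z_{i'}}(p)$ for some $i'\ne i$. Distinct polynomials $q_z$ agree at fewer than $\ell$ points, so
\[
|Q_i|\le2\xi P+v\ell\le 2P^{1-2\alpha}+P^{1/2}\le P^{1-\alpha}.
\]
The seeds $W(z_i,p)$ with $p\notin Q_i$ are not bad. They are also distinct, as their first two components show. Let $V$ be the vector of the at most $vP$ bits $\nm(X,W(z_i,p))$ with $p\notin Q_i$. By part~2 of Theorem~\ref{thm:indep}, $V$ is within
\[
2(vP)^\tau\tau\sqrt\epsilon\le\frac1{3v}
\]
of a $\tau$-wise independent distribution.

\medskip
\noindent\textbf{Fooling the DNF.} Let $F_i^0$ and $F_i^1$ be the functions of $V$ obtained by applying $F$ to the $i$th block, with all positions in $Q_i$ set to $0$ and to $1$ respectively. By monotonicity, $F_i^0(V)\le E(X,z_i)\le F_i^1(V)$. Consider the circuit
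\[
\Psi=\varphi(F_1^0,\dots,F_h^0)\ \wedge\ \bigwedge_{i=1}^h\bigl(F_i^0\vee\neg F_i^1\bigr).
\]
It has depth at most $7$ and size $s\cdot\poly(P)$. If $\Psi(V)=1$, then $E(X,z_i)=F_i^0(V)$ for all $i$, and hence $\varphi(E(X,z_1),\dots,E(X,z_h))=1$.

Now give $\Psi$ a uniform input, and fill the positions in the sets $Q_i$ with uniform bits as well. The $h$ resulting values of $F$ are independent, and jointly $vP^{-\beta}$-close to uniform. By the influence bound, $F_i^0=F_i^1$ for all $i$ except with probability $vP^{-\beta}$. So $\Psi$ accepts a uniform input with probability at least
\[
\Pr_u[\varphi(u)=1]-2vP^{-\beta}\ \ge\ \Pr_u[\varphi(u)=1]-\frac1{3v}.
\]
Passing to a $\tau$-wise independent input loses at most $1/(3v)$, and passing from there to $V$ loses at most another $1/(3v)$. This proves the lemma.
\end{proof}

\begin{thebibliography}{GUV09}

\bibitem[AGM03]{AGM03} N.~Alon, O.~Goldreich, and Y.~Mansour. Almost $k$-wise independence versus $k$-wise independence. \emph{Information Processing Letters} 88(3), 2003.

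\bibitem[BZ74]{BZ74} E.~L.~Blokh and V.~V.~Zyablov. Coding of generalized concatenated codes. \emph{Problemy Peredachi Informatsii} 10(3), 1974.

\bibitem[Bra10]{Bra10} M.~Braverman. Polylogarithmic independence fools $\mathrm{AC}^0$ circuits. \emph{Journal of the ACM} 57(5), 2010.

\bibitem[CGL20]{CGL20} E.~Chattopadhyay, V.~Goyal, and X.~Li. Nonmalleable extractors and codes, with their many tampered extensions. \emph{SIAM Journal on Computing} 49(5), 2020.

\bibitem[CZ19]{CZ19} E.~Chattopadhyay and D.~Zuckerman. Explicit two-source extractors and resilient functions. \emph{Annals of Mathematics} 189(3):653--705, 2019.

\bibitem[CCS25]{CCS25} Y.~Chen, M.~Cheraghchi, and N.~Shagrithaya. Optimal erasure codes and codes on graphs. arXiv:2504.03090, 2025.

\bibitem[GRS06]{GRS06} A.~Gabizon, R.~Raz, and R.~Shaltiel. Deterministic extractors for bit-fixing sources by obtaining an independent seed. \emph{SIAM Journal on Computing} 36(4), 2006.

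\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{Journal of the ACM} 56(4), 2009.

\bibitem[KPS25]{KPS25} S.~Kopparty, A.~Potukuchi, and H.~Sha. Error-correcting graph codes. \emph{ITCS 2025}, LIPIcs 325, 67:1--67:20. arXiv:2406.13867.

\bibitem[Li15]{Li15} X.~Li. Improved constructions of two-source extractors. arXiv:1508.01115, 2015.

\bibitem[Li23]{Li23} X.~Li. Two source extractors for asymptotically optimal entropy, and (many) more. \emph{FOCS 2023}, 1271--1281.

\bibitem[LZ24]{LZ24} X.~Li and Y.~Zhong. Two-source and affine non-malleable extractors for small entropy. \emph{ICALP 2024}.

\bibitem[Sho90]{Sho90} V.~Shoup. New algorithms for finding irreducible polynomials over finite fields. \emph{Mathematics of Computation} 54, 1990.

\bibitem[WZ99]{WZ99} A.~Wigderson and D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica} 19(1), 1999.

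\bibitem[YEY20]{YEY20} L.~Yohananov, Y.~Efron, and E.~Yaakobi. Double and triple node-erasure-correcting codes over complete graphs. \emph{IEEE Transactions on Information Theory} 66(7):4089--4103, 2020.

\bibitem[YY19]{YY19} L.~Yohananov and E.~Yaakobi. Codes for graph erasures. \emph{IEEE Transactions on Information Theory} 65(9):5433--5453, 2019.

\bibitem[Zab26]{Zab26} A.~L.~Zabokritskiy (Yohananov). Binary multiple-node-erasure-correcting codes over complete graphs: constructions, $q$-ary metric balls, and duality. arXiv:2609.01474, 2026.

\end{thebibliography}

\end{document}
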